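# Localization of Bernoulli random band matrices at the scale $W^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the bulk eigenvectors of a one-dimensional block random band matrix of bandwidth $W$ decay exponentially on the scale $W^{2+\varepsilon}$. The entries may have any bounded distribution with mean zero and variance one, for example random signs. The exponent $2$ is optimal. Previous polynomial bounds required the entries to have a density.

## 1. Introduction

Let $\xi$ be a bounded real random variable with mean $0$ and variance $1$, and put $\sigma=(3W)^{-1/2}$. Arrange $n$ blocks of $W$ sites on a line or a ring, and let $N=nW$. Let $H$ be the symmetric block tridiagonal matrix with blocks $H_{jj}=A_j$ and $H_{j,j+1}=B_j$. Up to symmetry, the entries of these blocks are independent copies of $\sigma\xi$.

The band matrix conjecture [CMI, FM] predicts that bulk eigenvectors have localization length of order $W^2$, whatever the entry distribution.

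**Previous results.** Delocalization for $W\ge N^{1/2+\varepsilon}$ was proved by Yau and Yin [YY] for Gaussian entries, and by Erdős and Riabov [ER] for general entries.

For Gaussian entries, localization was proved for $W\ll N^{1/8}$ in [Sch], for $W\ll N^{1/7}$ in [PSSS], and for $W\ll N^{1/4}$ in [CS, CPSS]. Drogin [D1] obtained the sharp length $W^2$ for entries with a positive $C^2$ density whose logarithm has bounded second derivative. Later work treats the Gaussian block Anderson model [D2, Y], and Poisson and critical statistics for Gaussian band matrices [FZ, GR].

For singular distributions, localization is known for models of fixed width with invertible hopping [KLS, MS]. To my knowledge, no polynomial bound on the localization length was known for discrete entries. Other entry distributions are the first open question in [D1], which notes that the proof there seems very difficult to adapt to Bernoulli entries.

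**Theorem.** Fix $\varepsilon,\vartheta>0$. There is $c>0$ such that the following holds for all large $W$ and all $n\le e^{W^c}$, with probability at least $1-e^{-W^c}$. Every unit eigenvector $\psi$ of $H$ with eigenvalue in $[-2+\vartheta,2-\vartheta]$ has a centre $x_0$ such that
$$|\psi(x)|\le \exp\big(1-\operatorname{dist}(x,x_0)/W^{2+\varepsilon}\big)\qquad\text{for all }x.$$

Thus all bulk eigenvectors are localized when $(\log N)^C\le W\le N^{1/2-\varepsilon}$. On the ring they are delocalized when $W\ge N^{1/2+\varepsilon}$, by [ER]. So the transition exponent is $1/2$ for every bounded entry distribution. The theorem does not remove the factor $W^\varepsilon$ and does not cover the spectral edges.

**Method.** The key idea comes from Nguyen's work on products of discrete random matrices [N, §3]. Absence of arithmetic structure persists under the random dynamics, so a discrete random row acts like a continuous one.

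We apply this idea to the Schur complement recursion of $H$. A segment of about $W^2$ sites transmits only a few channels. The solutions carrying these channels have no arithmetic structure. As a result, one discrete row makes the transmitted amplitude fluctuate, even after conditioning on everything that the recursion passes on.

Fluctuations give decay by Schenker's principle [Sch], with Drogin's conditioning on directions [D1]. A related restriction to a few directions appears for Gaussian entries in [Y].

## 2. Preliminaries

Fix
$$\delta=10^{-4}\min(\varepsilon,1),\qquad K=W^\delta,\qquad k=\lfloor K\rfloor,\qquad D=e^K,\qquad \eta=K^{20}/W .$$
Constants $c,C$ may depend on $\xi,\varepsilon,\vartheta$, and $W$ is large. The pairing $\langle u,v\rangle$ is bilinear, and $\langle X\rangle$ is the normalized trace. We write $X\prec Y$ if $\mathbb P(|X|>W^aY)\le W^{-A}$ for all fixed $a,A>0$ and large $W$. The letter $\xi$ also denotes a vector of independent copies of $\xi$, and $\xi'$ is an independent copy.

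For an interval $\Lambda$ of blocks, let $G_\Lambda=(H_\Lambda-E)^{-1}$. Its *corner* is its (first, last) block.

We use four standard inequalities.

* **Esseen.** $\sup_a\mathbb P(|X-a|\le s)\le Cs\int_{-1/s}^{1/s}|\mathbb Ee^{itX}|\,dt$.
* **Tensorization** [RV]. If $X_1,\dots,X_q$ are independent and $\mathbb P(|X_i|<s)\le Ls$ for $s\ge1$, then $\mathbb P(\sum X_i^2<s^2q)\le (CLs)^q$ for $s\ge1$.
* **Hanson–Wright.** Let $\zeta$ have independent bounded centered entries, and let $q=\langle\zeta,Q\zeta\rangle-\mathbb E\langle\zeta,Q\zeta\rangle$. Then $\mathbb P(|q|>t)\le2\exp(-c\min(t^2/\|Q\|_{HS}^2,\,t/\|Q\|))$. In particular, if the entries have variance $2$ and $\|T\|\le1$,
$$\mathbb P(\|T\zeta\|\le\|T\|_{HS})\le 2e^{-c\|T\|_{HS}^2}.\tag{1}$$
* **Kolmogorov–Rogozin.** A sum of $q$ independent variables with densities at most $L$ lies in a given interval $I$ with probability at most $C(1+L|I|)/\sqrt q$.

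The one deep input is the following consequence of the local law with off-diagonal decay in [ER]. Our variance profile is covered by Example 2.3 and Proposition 2.8 there.

**Theorem ER.** Fix a small $\omega>0$ and any $a,A>0$. Let $H^\circ$ be the model on a ring of $\ell=\lfloor W^{1-\omega}\rfloor$ blocks. Let $|E|\le2-\vartheta$ and $R(s)=(H^\circ-E-is)^{-1}$, where $s\in\{W^{2\omega}\ell^{-2},W^{3\omega}\ell^{-2}\}$. With probability at least $1-W^{-A}$, all $|R(s)_{xx}|\le2$, and $|R(s)_{xy}|\le W^{-A}$ whenever $\operatorname{dist}(x,y)\ge a\ell W$.

### Junctions

A *junction* is a pair of adjacent blocks. The Schur complement of $H_\Lambda-E$ onto a junction has the form $V-F$. Here $V$ is a full symmetric matrix with independent entries $\sigma\xi$. The matrix $F=F_L\oplus F_R$ is block diagonal and independent of $V$.

To include minors, $V$ will denote such a matrix of any size $p=2W-O(1)\le2W$. In statements about $V-F$ alone, $F$ is deterministic, real and symmetric. Call $F$ **tame** if
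$$F=F_0+F_1,\qquad \|F_0\|\le CK^4,\qquad\operatorname{rank}F_1\le W/K^2 .$$
Tameness passes to minors and to bounded perturbations.

Let $Y=V-F$, let $z$ be a site, and let primes on matrices and vectors denote deletion of $z$. Write the off-diagonal part of column $z$ as $h-f$, where $f$ comes from $F$. With $G'=(Y')^{-1}$, put
$$Z=Y_{zz}-\langle h-f,G'(h-f)\rangle,\qquad g(u)=u_z-\langle h-f,G'u'\rangle .$$
Schur's formula reads
$$\langle u,Y^{-1}v\rangle=\langle u',G'v'\rangle+g(u)g(v)/Z. \tag{2}$$
In particular $(Y^{-1})_{zz}=1/Z$ and $(Y^{-1}v)_z=g(v)/Z$.

**Lemma 1.** Let $Y=A_1\oplus\dots\oplus A_b+X$, where $b$ is fixed and $X$ is symmetric and independent of the $A_j$. Let $W^{-1/10}\le s\le1$. With probability at least $1-e^{-\sqrt W}$, the matrix $Y$ has at most $CbWs^{2/3}$ eigenvalues in $[-s,s]$.

*Proof.* Let $G=(Y-is)^{-1}$ and $a=W^{-1}\operatorname{tr}G_{jj}$. Condition on everything except $A_j$. Taylor expansion in each entry gives
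$$W^{-1}\mathbb E\operatorname{tr}(A_jG_{jj})=-\tfrac13\mathbb Ea^2+O(W^{-1/2}s^{-3}).$$
By Cauchy–Schwarz and $sG^*G=\operatorname{Im}G$, the left side is $O((|\mathbb Ea|/s)^{1/2})$.

Resampling a row and column changes $a$ by $O(1/(Ws))$. So $a$ is subgaussian about its mean on the scale $W^{-1/2}s^{-1}$. Hence $|\mathbb Ea|^2\le C(|\mathbb Ea|/s)^{1/2}+C$, and $|a|\le Cs^{-1/3}$ with the required probability. The number of eigenvalues in $[-s,s]$ is at most $2s\operatorname{Im}\operatorname{tr}G$. ∎

For a junction, $F_L=E+B^T(A+X)^{-1}B$, where $A$ and $B$ are the adjacent blocks, and similarly for $F_R$. At an end of $\Lambda$ the second term is absent. Also $\|B\|,\|V\|\le C$ outside probability $e^{-cW}$. Taking $s=K^{-7/2}$ gives:

$(*)$ *For $|E|\le4$, outside probability $Ce^{-\sqrt W}$, the matrix $F$ of a given junction is tame whenever the inverses involved exist.*

## 3. Absence of arithmetic structure

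We measure structure by the following version of the Tao–Vu norm [TV]:
$$[x]^2=\sum_i\mathbb E\operatorname{dist}\big((\xi-\xi')x_i,2\pi\mathbb Z\big)^2 .$$
It satisfies the triangle inequality, $[x]\le\sqrt2\|x\|$, and $|\mathbb Ee^{i\langle x,\xi\rangle}|\le e^{-c[x]^2}$.

The next lemma is our form of Nguyen's stability estimate. It uses the lattice nets of [RV], and it restricts to a small set of coordinates as in [V].

**Lemma 2.** Let $F$ be tame. Let $U$ be a subspace and $I$ a set of sites, with $\dim U,|I|\le CW/K^2$. Let $K^2\le\kappa\le K^{200}$ and $R=\kappa K^5$. With probability at least $1-e^{-cW}$,
$$(V-F)x\in U,\quad R\le\|x\|\le D\qquad\Longrightarrow\qquad [x_{I^c}]>\kappa .$$

*Proof.* Add the range of $F_1$ to $U$. We may then assume $\|F\|\le CK^4$. We work on the event $\|V\|\le C$.

Call $x$ *structured* if $R\le\|x\|\le D$ and $[x_{I^c}]\le\kappa$. Call it *primitive* if, in addition, no $tx$ with $0<t<1$ is structured. It suffices to exclude primitive solutions with $r\le\|x\|\le2r$, for each of the $O(K)$ values $r=2^jR\le D$.

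If $x$ is structured, there is $a\in[1,C]$ such that $ax_{I^c}$ is within $C\kappa$ of $2\pi\mathbb Z^{I^c}$. Round $a$ and the coordinates of $x_I$ to multiples of $1/D$. This shows that the primitive vectors in the shell have a $C\kappa$-net, consisting of such vectors, of size $e^{o(W)}\mathcal N$. Here $\mathcal N$ counts the integer points in a ball of radius $Cr$, so
$$\mathcal N\le(2p+1)^{Cr^2}\qquad\text{and}\qquad \mathcal N\le (C+Cr/\sqrt W)^p .$$
The ball of radius $CK^4D$ in $U$ has a unit net of size $e^{o(W)}$. So it remains to bound
$$P=\mathbb P(\|Vy-w\|\le C\kappa K^4)$$
for a fixed primitive $y$ in the shell and a fixed $w$.

For a set $T$ of sites, the entries $V_{ij}$ with $i\notin T$ and $j\in T$ are independent. We use only these entries and condition on the others.

*Case $r\le\sqrt W/K$.* Here $\mathcal N=e^{o(W)}$. Let $T$ be the $\lceil p/2\rceil$ largest coordinates of $y$. By Paley–Zygmund, each coordinate of $Vy-w$ outside $T$ has modulus at least $c\sigma\|y\|$ with probability at least $c$. Since $\|y\|\ge\kappa K^5$, we get $P\le e^{-cW}$.

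*Case $r>\sqrt W/K$.* Primitivity gives $[ty]>\kappa$ for $R/r\le t<1$. Put each site in $T$ independently with probability $K^{-2}$. Chernoff's bound and a $D^{-2}$-grid in $t$ show that some $T$ satisfies
$$|T|\le4W/K^2,\qquad [ty_T]\ge K/2\quad\text{for }R/r\le t<1 .$$
By Esseen's inequality, $\sup_a\mathbb P(|\langle y_T,\xi_T\rangle-a|\le s)\le CsR/r$ for $s\ge1$. Tensorization gives $P\le(CR^2/r)^{p-|T|}$. Therefore
$$e^{o(W)}\mathcal NP\le e^{o(W)}D^{|T|}\big(CKR^2/\sqrt W\big)^p\le e^{-W}.\qquad∎$$

We will twice use the following observation. Suppose a symmetric matrix $Y$ has between $1$ and $q$ eigenvalues in $[-\rho,\rho]$. Then
$$|\operatorname{tr}(Y-\lambda)^{-1}|\ge \frac1{16q\rho}\quad\text{for at least half of }\lambda\in[-\rho,\rho].\tag{3}$$
Indeed, the trace has at most $q+1$ monotone branches there, each with slope at least $1/(4\rho^2)$.

**Lemma 3 (Wegner estimate).** Let $Y=V-F$ with $F$ tame, or let $Y=H_\Lambda-E$ with $|E|\le3$ and $|\Lambda|\ge2$. Let $N_Y$ be the size of $Y$. For $0<\rho\le1$,
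$$\mathbb P(\operatorname{dist}(0,\operatorname{spec}Y)\le\rho)\le 8N_Y^3\big(\sqrt\rho+e^{-K/3}\big).$$

*Proof.* By Fubini, for almost every $\lambda$ all principal submatrices of $Y-\lambda$ are almost surely invertible. For such $\lambda\in[-1,1]$ and any site $z$, we claim that $Z=1/(Y-\lambda)^{-1}_{zz}$ satisfies
$$\mathbb P(|Z|\le s)\le W\sqrt s+e^{-K/3}.\tag{4}$$
The lemma then follows from (3) with $q=N_Y$ and a union bound over $z$.

By $(*)$, it suffices to treat $V-F$ with $F$ tame. Write $h=\sigma\xi$. Fix a set $I$ of $\lceil2W/K^2\rceil$ sites other than $z$, and put $\zeta=\xi_I-\xi_I'$ and $w=2\sigma^2G'\zeta$. Decoupling by Cauchy–Schwarz, as in [CTV], gives
$$\mathbb P(|Z|\le s)^2\le\mathbb E\sup_a\mathbb P_{\xi_{I^c}}\big(|\langle w_{I^c},\xi_{I^c}\rangle-a|\le2s\big).$$

Let $\Pi$ project onto the orthogonal complement of the range of $F_1'$. Then $\|\Pi1_I\|_{HS}^2\ge W/K^2$ and $\Pi\zeta=\Pi(V'-F_0')G'\zeta$. By (1), $\|w\|\ge W^{-5/4}$ outside probability $e^{-\sqrt W}$.

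Apply Lemma 2 to the minor, with $U=\mathbb R^I$ and $\kappa=K^2$. Esseen's inequality then bounds the inner probability by $CK^7\max(s/\|w\|,1/D)$. This proves (4). ∎

From now on $\omega=\delta/5$ and $\ell=\lfloor W^{1-\omega}\rfloor$.

**Lemma 4 (few channels).** Fix $A>0$. Let $|\Lambda|=\ell$ and $|E|\le2-\vartheta$. With probability $1-O(W^{-6})$, the corner of $G_\Lambda$ is within $W^{-A}$ in norm of a matrix of rank at most $k$.

*Proof.* By Lemma 3 we may assume $\|G_\Lambda\|\le W^{30}$. Close $\Lambda$ into a ring $H^\circ$ by adding an independent coupling. Put $s=W^{2\omega}\ell^{-2}$ and $R=R(s)$.

For a unit vector $y$ in the last block, let $\psi=G_\Lambda y$. Then $w=(H^\circ-E)\psi$ is supported on the two end blocks, and $\|w\|\le W^{31}$. For any fixed $r$,
$$\psi=\sum_{j<r}(-isR)^jRw+(-isR)^r\psi .$$
By Theorem ER, the sum is smaller than any power of $W$ on the two middle blocks. The same theorem shows that $H^\circ$ has at most $CW^{4\omega}\le k$ eigenvalues within $sW^\omega$ of $E$. So $(sR)^r$ is within $W^{-r\omega}$ of a matrix of rank at most $k$.

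Finally, let $\chi$ be the indicator of the left half of $\Lambda$. Then $\chi\psi=G_\Lambda(H_\Lambda\chi-\chi H_\Lambda)\psi$. This expresses the first block of $\psi$ through the two middle blocks, by a linear map of norm at most $W^{31}$. Take $r$ large. ∎

## 4. A local law at a junction

Put $\alpha=p\sigma^2$ and $G_s=(V-F-is)^{-1}$. Let $m=m_F(s)$ be the solution with $\operatorname{Im}m>0$ of Pastur's equation
$$m=\langle M\rangle,\qquad M=M_s=-(F+is+\alpha m)^{-1}.$$
It is the Stieltjes transform at $is$ of a probability measure. Taking imaginary parts gives $\alpha\langle M^*M\rangle\le1$. Hence $|m|\le C$ and
$$|1-\alpha\langle M^2\rangle|\ge2\alpha(\operatorname{Im}m)^2.\tag{5}$$

Call $F$ **regular** if $\operatorname{Im}m_F(s)\ge\beta$ for $0<s\le2$, with $\beta>0$ independent of $W$.

Differentiating Pastur's equation and using (5) shows that $(\operatorname{Im}m)^3$ is $C$-Lipschitz in $s$. Also $s\operatorname{Im}m$ is increasing. Therefore, for constants $b,s_0>0$,
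$$\operatorname{Im}m_F(s_0)\ge b\ \text{ and }\ s_0\le cb^3\quad\Longrightarrow\quad F\text{ is regular}.\tag{6}$$

Define the Euclidean norm $|v|_F=\|(F+i)^{-1}v\|\le\|v\|$. For regular $F$ and $s\le2$ we have $\|Mv\|\asymp|v|_F$. For real $v$ we also have $\operatorname{Im}\langle v,Mv\rangle\asymp|v|_F^2$.

Since $F$ is unbounded, we need a local law with errors in this norm. The proof follows the methods of [KY, HKR].

**Lemma 5.** For regular $F$, deterministic $u,v$, and $\eta\le s\le2$,
$$\langle u,(G_s-M_s)v\rangle\prec(Ws)^{-1/10}|u|_F|v|_F .$$

*Proof.* Write $G=G_s$, $d=\langle G\rangle-m$ and $\mathcal D=(V+\alpha\langle G\rangle)G$. Then
$$G-M=-G(V+\alpha m)M=-M\mathcal D+\alpha dMG.\tag{7}$$

*Step 1: fluctuations.* Let $L$ be a fixed small power of $K$. Suppose that for all deterministic $a,v$,
$$\langle a,Gv\rangle\prec L\|a\||v|_F,\qquad\|Gv\|\prec Ls^{-1/2}|v|_F.\tag{8}$$
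We show that, with an absolute constant $C$,
$$X:=\langle a,\mathcal Dv\rangle\prec\theta\|a\||v|_F,\qquad\theta=L^C(Ws)^{-1/8}.\tag{9}$$

Normalize $\|a\|=|v|_F=1$. Put $\Psi=(Ws)^{-1/2}$, $y=Gv$, and
$$b=a-\mathcal D^Ta=GM^{-1}a-\alpha dGa .$$
Since $|M^{-1}a|_F\asymp1$, the vector $b$ obeys the same bounds as $y$, with $L^2$ in place of $L$. For $\partial=\partial/\partial V_{ij}$ with $i\ne j$,
$$\partial y_j=-G_{jj}y_i-G_{ji}y_j,\qquad \partial X=b_iy_j+b_jy_i-2\sigma^2(G^2)_{ij}\langle a,y\rangle .$$
For $i=j$ there is a factor $1/2$.

All further derivatives are polynomials in $d$, $\langle a,y\rangle$, and entries of $G$, $\sigma^2G^2$, $y$, $Ga$ and $GM^{-1}a$. Each of these is $\prec L^2$. This remains true when $V_{ij}$ moves by $O(\sigma)$, which changes $X$ by $\prec\sigma L^C$. By (7), all these quantities are deterministically at most $W^C$, so exceptional events are negligible.

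Let $P=X^{r-1}\bar X^r$. Then $\mathbb E|X|^{2r}=\mathbb EXP$, where $X=\sum a_iV_{ij}y_j+\alpha\langle G\rangle\langle a,y\rangle$. Apply the expansion
$$\mathbb EV_{ij}\Phi=\sigma^2\mathbb E\partial\Phi+\tfrac12\sigma^3\mathbb E\xi^3\,\mathbb E\partial^2\Phi+O(\sigma^4\mathbb E\sup|\partial^3\Phi|)$$
to $\Phi=y_jP$. We bound the coefficients of the remaining powers of $X$ and $\bar X$.

* At first order, the terms $G_{jj}y_i$ cancel $\alpha\langle G\rangle\langle a,y\rangle$. The remaining coefficients are $\sigma^2\langle a,Gy\rangle$, $\sigma^2\sum a_iy_j\partial X$, and the same sum with $\partial\bar X$. They are $\prec L^C\Psi^2$ by (8). The corrections for $i=j$ are $\prec L^CW^{-1/2}$.
* At second order, each term contains a factor $y_j$, $b_j$, $G_{ij}$ or $\sigma^2(G^2)_{ij}$, possibly conjugated. The modulus of this factor has average $\prec L^2\Psi$ over $j$. Since $\sigma^3p\sum|a_i|\le C$, the coefficients are $\prec L^C\Psi$.
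* In the remainder, $\sigma^4p\sum|a_i|\le CW^{-1/2}$.

Thus
$$\mathbb E|X|^{2r}\le W^{o(1)}L^C\Psi\sum_{j=1}^4\mathbb E(|X|+L^C\Psi)^{2r-j}.$$
Hölder's and Markov's inequalities give (9).

*Step 2: the first scale.* For $2\le s\le3$ and any $F$, the first identity in (7) gives (8). The second gives $(1-\alpha\langle MG\rangle)d=-\langle M\mathcal D\rangle$, where $|\alpha\langle MG\rangle|\le1/4$. So $d\prec\theta$, and the claimed estimate follows from (7).

*Step 3: induction.* Assume the estimate at $s'$, and let $\max(\eta,s'/L)\le s\le s'$. We have
$$s'G_{s'}^*G_{s'}=\operatorname{Im}G_{s'},\qquad\|G_sv\|\le L\|G_{s'}v\|,\qquad G_s-G_{s'}=i(s-s')G_sG_{s'} .$$
These give (8) at $s$. Insert (7) into itself, take the trace, and use (5). The result is
$$|d|\prec L\theta+L|d|^2 .$$
By a grid argument this holds simultaneously on the whole interval. At $s'$ we have $d\prec K^{-2}\ll L^{-2}$, so continuity gives $d\prec L\theta$ throughout.

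Now (7) gives the estimate with error $L^2\theta$. This is at most $(Ws)^{-1/10}$ if $L$ is a small enough power of $K$. Finitely many steps reach $\eta$. ∎

Step 2 needs no regularity. Together with Vitali's theorem and the concentration used in Lemma 1, it gives, for each fixed $s>0$,
$$\langle G_s\rangle-m_F(s)\to0\quad\text{in probability, uniformly in }F.\tag{10}$$
By (6), (10) and interlacing, regularity survives deletion of a site and perturbations of norm $o(1)$, with a smaller $\beta$.

**Lemma 6.** Let $|E|\le2-\vartheta$ and $|\Lambda|\le W^2$. For a junction at least $\sqrt W$ blocks from both ends of $\Lambda$, the matrix $F$ is regular with probability $1-o(1)$, uniformly.

*Proof.* The inverses below exist with probability $1-o(1)$, by Lemma 3. Choose constants in this order: $n_*$ large, $s_0\le n_*^{-2}$, and $s_1\le s_0$ small.

Let $Y$ be the Schur complement of $H_\Lambda-E$ onto the junction $J$ together with $n_*$ blocks on each side. Let $g_j$ be the normalized trace of the $j$th diagonal block of
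$$(Y-is_01_J-is_11_{J^c})^{-1}.$$
This matrix and the inverses of the corresponding minors have norm at most $1/s_1$. So Schur's formula and Hanson–Wright give, with probability $1-o(1)$, for all blocks except the two extreme ones,
$$-1/g_j=E_j+(Sg)_j,\qquad (Sg)_j=\tfrac13(g_{j-1}+g_j+g_{j+1}).$$
Here $|E_j-E|\le2s_0$, $\operatorname{Im}E_j>0$ and $\operatorname{Im}g_j>0$.

Taking imaginary parts gives $(S\operatorname{Im}g)_j\le\operatorname{Im}g_j/|g_j|^2$. Hence $|g_j|^2\le3$. Also $w_j=\sqrt{\operatorname{Im}g_j}$ satisfies $(Sw)_j\le w_j/|g_j|$. By Schur's test, for real $x$ supported on the non-extreme blocks,
$$\langle x,Sx\rangle\le\sum x_j^2/|g_j|.\tag{11}$$

Let $\mu=(-E+i\sqrt{4-E^2})/2$ and $d_j=g_j-\mu$. Then $|\mu|=1$ and
$$d_j/(g_j\mu)=(Sd)_j+O(s_0).$$
Multiply by $\bar d_jg_j\mu/|g_j|$ and take real parts. Since $\cos\arg(g_j\mu)\le|E|/2$,
$$|d_j|^2/|g_j|+c|d_j|^2\le|d_j|(S|d|)_j+Cs_0 .$$
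Sum over an interval $[a,b]$ with $a-1$ and $b+1$ non-extreme, and use (11):
$$c\sum_{j=a}^b|d_j|^2\le|d_{a-1}d_a|+|d_bd_{b+1}|+C/n_* .$$
The largest such interval gives $\sum|d_j|^2\le C$. We can therefore choose $[a,b]\supset J$ with boundary terms $O(1/n_*)$. Thus $|d_j|^2\le C/n_*$ on $J$.

It remains to remove $s_1$. Apply Lemma 1 to $Y_{J^c}$ with $s=s_1^{1/3}$. Setting $s_1=0$ changes the Schur complement on $J$ by a matrix of rank at most $Cn_*Ws_1^{2/9}$, plus one of norm at most $Cs_1^{1/3}$. Both inverses on $J$ have norm at most $1/s_0$. So for small $s_1$ we get $\operatorname{Im}\langle G_{s_0}\rangle\ge\operatorname{Im}\mu/2$. Conclude by (10), conditionally on $F$, and (6). ∎

## 5. One discrete row acts like a continuous one

**Lemma 7.** Let $F$ be tame and regular, and let $G=(V-F)^{-1}$. With probability at least $1-K^{-22}$:

1. For every real $w$ and $K^{19}\le|t|\le\sqrt D$, we have $\big|\mathbb E_\xi e^{i\langle w,\xi\rangle+it\sigma^2\langle\xi,G\xi\rangle}\big|\le e^{-cK^4}$.
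2. $\|G\|_{HS}\le WK^{73}$.

*Proof.* Let $I$ consist of the $\lceil2W/K^2\rceil$ sites with the largest $\operatorname{Im}(M_\eta)_{xx}$. By Lemmas 2, 3 and 5, the following hold outside probability $W^{-10}$: the conclusion of Lemma 2 with $U=\mathbb R^I$ and $\kappa=K^2$; the bound $\|G\|\le W^{30}$; and
$$\|\eta G_\eta1_I\|_{HS}^2=\eta\sum_{x\in I}\operatorname{Im}(G_\eta)_{xx}\ge cK^{18}.$$

Put $\zeta=\xi_I-\xi'_I$ and $x=2t\sigma^2G\zeta$. By Cauchy–Schwarz, the square of the quantity in item 1 is at most $\mathbb E_\zeta e^{-c[x_{I^c}]^2}$. By (1), outside probability $2e^{-cK^{18}}$,
$$\|G\zeta\|\ge\|G_\eta\zeta\|\ge cWK^{-11}.$$
Then $K^7\le\|x\|\le D$, so $[x_{I^c}]\ge K^2$. This proves item 1, with failure probability $W^{-10}$.

Let $\rho=1/(WK^{62})$ and $|\lambda|\le\rho$. Apply item 1 to the minors of $V-F-\lambda$. By Esseen's inequality, each $Z=1/(V-F-\lambda)^{-1}_{zz}$ satisfies
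$$\mathbb P(|Z|\le s)\le CK^{19}s+W^{-9}\qquad(s>0).$$
By Lemma 5, $V-F$ has at most $q=CK^{20}$ eigenvalues in $[-\eta,\eta]$, outside probability $W^{-10}$. Put $T=1/(16q\rho)\asymp WK^{42}$. Then (3) gives
$$\mathbb P(\|G\|\ge1/\rho)\le W^{-10}+2\sup_\lambda\sum_z\mathbb E\min\Big(1,\frac1{T|Z|}\Big)\le CK^{-23}\log W.$$
Otherwise, $\|G\|_{HS}\le(1+\eta\|G\|)\|G_\eta\|_{HS}\le CK^{82}\sqrt{W/\eta}=CWK^{72}$. ∎

Now put $\tau=W^{-1000}$. Let $\Gamma$ be an independent symmetric matrix with independent standard Gaussian entries, and set
$$Y=V+\tau\Gamma-F,\qquad p=2W.$$
The noise lets us speak of densities. It is far too small to produce the fluctuations we need.

Call $(F,U_L,U_R)$ **good data** if:

* $F=F_L\oplus F_R$ is tame and regular, with $\|F\|\le W^{40}$;
* $U_L$ and $U_R$ are $k$-dimensional subspaces supported on the left and right block respectively.

Put $U=U_L\oplus U_R$. Choose bases of $U_L$ and $U_R$ that are orthonormal for $|\cdot|_F$. Call a site $z$ **admissible** if $|u+ae_z|_F\ge|u|_F/2$ for all $u\in U$ and $a\in\mathbb R$.

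For the rest of this section, $G_\eta=(Y-i\eta)^{-1}$ and $M=M_\eta$. Let $\Omega$ be the event that, for all $z$ and all $u,v\in U+\mathbb Re_z$,
$$|\langle u,(G_\eta-M)v\rangle|\le K^{-1/2}|u|_F|v|_F .$$
Apply Lemma 5 to orthonormal bases of these spaces, and add the noise by the resolvent identity. This gives $\mathbb P(\Omega^c)\le W^{-10}$. On $\Omega$, taking imaginary parts gives
$$\|G_\eta u\|\asymp\eta^{-1/2}|u|_F\qquad(u\in U+\mathbb Re_z).\tag{12}$$

**Lemma 8.** Assume good data and $\Omega$. Let $0\ne v\in U_R$ and $\varphi=Y^{-1}v$. Let $y=(\langle u_a,\varphi\rangle)_{a\le k}$, where $(u_a)$ is the basis of $U_L$. Then at least $cWK^{-20}$ admissible sites $z$ satisfy
$$\varphi(z)\neq0,\qquad\|y\|\le K^{11}|\varphi(z)|.\tag{13}$$

*Proof.* We have $\|\varphi\|\ge\|G_\eta v\|$, so $\|Mv\|\asymp|v|_F\le C\sqrt\eta\|\varphi\|$. Also $\varphi=G_\eta v-i\eta G_\eta\varphi$. Hence
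$$|\langle u,\varphi-Mv\rangle|\le C\sqrt\eta\,|u|_F\|\varphi\|\qquad(u\in U+\mathbb Re_z).\tag{14}$$
Since $M$ is block diagonal, $\langle u_a,Mv\rangle=0$. So $\|y\|\le C\sqrt{k\eta}\|\varphi\|$. Taking $u=e_z$ gives $|\varphi(z)|\le C\sqrt\eta\|\varphi\|$.

If $z$ is not admissible, the angle between $e_z$ and $U$ in the norm $|\cdot|_F$ is below $30^\circ$. Summing over the $2k$ basis vectors $u$ of $U$,
$$\sum_{z\text{ not admissible}}|e_z|_F^2\le2\sum_u\|(F^2+1)^{-1}u\|^2\le4k .$$
By (14), these sites carry a fraction $O(k\eta)=o(1)$ of $\|\varphi\|^2$. The sites with $\varphi(z)^2<\|\varphi\|^2/(4W)$ carry at most half. So at least $c/\eta$ sites remain, and they satisfy (13). ∎

Fix a site $z$ and define $g$ and $Z$ for $Y$ as in (2). Now $h=\sigma\xi+\tau\gamma$ with $\gamma$ a standard Gaussian vector. Let $g_L,g_R\in\mathbb R^k$ list the values of $g$ on the two bases.

**Proposition 9.** Assume good data, and let $z$ be admissible. With probability $1-O(K^{-22})$ over the minor $(V',\Gamma')$, the conditional law of $(g_L,g_R,Z)$ has a $C^1$ density $\varrho$ with
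$$\int_{\|X\|\le2D}\|\nabla\varrho(X)\|\,dX\le K^{222},\qquad\int_{\|X\|>D}\varrho\le e^{-W}.$$

*Proof.* Outside probability $O(K^{-22})$, the minor has these properties:

* $\|\tau\Gamma'\|\le W^{-3}$, and $G'$ satisfies both conclusions of Lemma 7;
* $Y'$ satisfies the conclusion of Lemma 2 with $I=\emptyset$, $\kappa=K^{200}$ and the subspace $\{u':u\in U\}+\mathbb Rf$;
* $\Omega$ has conditional probability greater than $1/2$.

Here we condition on $\Gamma'$ and absorb it into $F'$. Fix such a minor. The tail bound holds because $\|F\|$ and $\|G'\|$ are polynomially bounded.

For $u\in U$ and $t\in\mathbb R$, let $\chi(u,t)=\mathbb Ee^{i(g(u)+tZ)}$ and $r=(|u|_F^2+t^2)^{1/2}$. Up to a constant, the phase is
$$tY_{zz}-\langle x,h\rangle-t\langle h,G'h\rangle,\qquad x=G'(u'-2tf).$$

*A lower bound for $x$.* Choose a value of the row for which $\Omega$ holds and $\|G'h\|\le C\sigma\|G'\|_{HS}$. Define $\psi$ by $\psi_z=-2t$ and $\psi'=x+2tG'h$. Then $Y\psi=u+ae_z$ for some $a$. By (12) and admissibility,
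$$\|\psi\|\ge\|G_\eta Y\psi\|\ge c\eta^{-1/2}|u|_F .$$
Therefore
$$\sigma\|x\|\ge cK^{-10}|u|_F-CK^{73}|t|.\tag{15}$$

*Range 1: $K^{19}\le|t|\le\sqrt D$.* Condition on $\gamma$. Lemma 7 gives $|\chi|\le e^{-cK^4}$.

*Range 2: $|t|\le K^{19}$ and $K^{220}\le r\le\sqrt D$.* Here $K^{205}\le\sigma\|x\|\le D$, so $[\sigma x]\ge K^{200}$. The matrix $Q=t\sigma^2G'$ satisfies $\|Q\|_{HS}\le K^{92}$. By Markov's and Chernoff's inequalities, a random set of density $K^{-186}$ yields a set $T$ with
$$\|Q_{TT}\|_{HS}\le2/K,\qquad[\sigma x_T]\ge K^{107}/2 .$$

Condition on $\gamma$ and $\xi_{T^c}$. Up to a constant and a sign, the phase in $\xi_T$ is $\langle w,\xi_T\rangle+q$, where $q=\langle\xi_T,Q_{TT}\xi_T\rangle-\operatorname{tr}Q_{TT}$. By Hanson–Wright, $\|w-\sigma x_T\|\le K^{95}$ outside probability $e^{-cK^6}$. In that case $[w]\ge K^{106}$.

Replace $e^{iq}$ by its Taylor polynomial of degree less than $j=\lceil K^3\rceil$. By Hanson–Wright, the error is at most $\mathbb E|q|^j/j!\le(C/K)^j$. As a polynomial in $\xi_T$, it has coefficients of total modulus at most $(CW)^j$. Each monomial involves at most $2j$ coordinates. So its expectation against $e^{i\langle w,\xi_T\rangle}$ has modulus at most $C^j\exp(-c(K^{212}-2\pi^2j))$. Hence $|\chi|\le e^{-K^3}$.

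*Range 3: $r\ge\sqrt D$.* If $|t|\ge r^{1/3}$, the noise in $Y_{zz}$ gives $|\chi|\le e^{-\tau^2t^2/2}\le e^{-\sqrt r}$. Otherwise, condition on $\xi$ and use the Gaussian bound
$$\big|\mathbb Ee^{i\langle w,\gamma\rangle+i\langle\gamma,Q\gamma\rangle}\big|\le\exp\big(-\|w\|^2/(2+8\|Q\|^2)\big).$$
Here $\|w\|\ge W^{-C}r$ by (15), and $\|Q\|\le r^{1/3}$. Again $|\chi|\le e^{-\sqrt r}$.

*Conclusion.* The dimension is $2k+1$, so a ball of radius $2D$ has volume $e^{O(K^2)}$. The three ranges give
$$\int_{r\ge K^{220}}r|\chi|\le e^{-K^3/2}.$$
Thus $\varrho$ exists and is $C^1$.

Fix a coordinate direction. Convolve $\varrho$ in that direction with a rescaled fixed Schwartz kernel whose Fourier transform equals $1$ on $[-K^{220},K^{220}]$. The derivative of the convolution in that direction has $L^1$ norm at most $CK^{220}$. It differs from the derivative of $\varrho$ by at most $Ce^{-K^3/2}$ pointwise. Integrate over the ball and sum over the $2k+1$ directions. ∎

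## 6. Decay at the first scale

Let $\mathcal T(\Lambda)$ be the norm of the corner of $G_\Lambda$, with $\mathcal T=\infty$ if $G_\Lambda$ does not exist. Put $\nu=\lceil K^{600}\rceil$ and $n_0=2\nu+(\nu-1)\ell\le WK^{600}$.

**Proposition 10.** If $|\Lambda|=n_0$, then $\mathbb P(\mathcal T(\Lambda)>W^{-200})=o(1)$, uniformly in $|E|\le2-\vartheta$.

*Proof.*

*Step 1: a chain with low-rank couplings.* Divide $\Lambda$ into $\nu$ junctions separated by segments of $\ell$ blocks. The Schur complement of $H_\Lambda-E$ onto the junctions is block tridiagonal. Write its diagonal blocks as $V_i-F_i^0$ and its couplings as $C_i^0$. The matrices $F_i^0$ and $C_i^0$ are independent of all the $V_j$. Each $F_i^0$ is block diagonal, and $C_i^0$ maps the left block of junction $i+1$ to the right block of junction $i$.

Replace $C_i^0$ by a best approximation $C_i$ of rank at most $k$. Replace $V_i$ by $V_i+\tau\Gamma_i$, with independent $\Gamma_i$. If some segment is singular, set all $F_i^0$ and $C_i$ to zero. Define
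$$F_1=F_1^0,\qquad G_i=(V_i+\tau\Gamma_i-F_i)^{-1},\qquad F_{i+1}=F_{i+1}^0+C_i^TG_iC_i .$$
These inverses exist almost surely. Choose $k$-dimensional spaces $U_{R,i}\supset\operatorname{ran}C_i$ and $U_{L,i}\supset\operatorname{ran}C_{i-1}^T$ in the appropriate blocks. The data $(F_i,U_{L,i},U_{R,i})$ are independent of $(V_i,\Gamma_i)$.

By Lemmas 3 and 4, with probability $1-o(1)$ all subintervals of $\Lambda$ with at least two blocks have resolvent norm at most $W^{30}$, and all $\|C_i-C_i^0\|\le\tau$. We may also assume all $\|\Gamma_i\|\le W$.

Then the inverse of each leading principal block submatrix of the Schur complement changes by at most $W^{-900}$. In particular, $F_i$ is within $o(1)$ of the true matrix $F$ of junction $i$ in the interval ending with segment $i$. By $(*)$ and Lemma 6, for each $1<i<\nu$ the data are good and the corresponding event $\Omega_i$ holds, with probability $1-o(1)$ uniformly in $i$.

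Let $v$ be an independent uniform unit vector in $\mathbb R^{2W}$. Put
$$\varphi_\nu=G_\nu v,\qquad\varphi_i=G_iC_i\varphi_{i+1}.$$
Up to sign, $\varphi_1$ is the $(1,\nu)$ block of the modified inverse applied to $v$. With probability $1-o(1)$, we have $\|\varphi_1\|\le2W^{30}$, and this block has norm at most $W\|\varphi_1\|$. So it suffices to prove
$$\mathbb P\big(W^{-202}\le\|\varphi_1\|\le2W^{30}\big)=o(1).\tag{16}$$

*Step 2: conditional independence.* For $1<i<\nu$, choose an independent uniform site $z_i$ in junction $i$. Form $(g_{L,i},g_{R,i},Z_i)$ at this site. Let $\mathcal A$ be the $\sigma$-algebra generated by:

* the vector $v$ and all the sites $z_i$;
* all entries of $H$ and of the $\Gamma_i$, except row and column $z_i$ of $V_i$ and $\Gamma_i$ for $1<i<\nu$;
* all the pairs $(g_{R,i},Z_i)$.

By (2), $F_{i+1}$ depends on row $z_i$ only through $(g_{R,i},Z_i)$. Hence all the $F_i$ are $\mathcal A$-measurable. Moreover, given $\mathcal A$, the vectors $g_{L,i}$ are independent. Each has its conditional law given its own data, site, minor and $(g_{R,i},Z_i)$.

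Let $y_i\in\mathbb R^k$ list the pairings of $\varphi_i$ with the basis of $U_{L,i}$. The vector $C_i\varphi_{i+1}\in U_{R,i}$ is a linear function of $y_{i+1}$. So (2) gives
$$y_i=P_iy_{i+1}+\varphi_i(z_i)\,g_{L,i},\qquad\varphi_i(z_i)=\langle p_i,y_{i+1}\rangle,\qquad\varphi_1=P_1y_2,\tag{17}$$
where $P_i$, $p_i$ and $y_\nu$ are $\mathcal A$-measurable.

Let $\hat y_i=y_i/\|y_i\|$, with $\hat0=0$. Let $\mathcal B$ be generated by $\mathcal A$ and all the $\hat y_i$. If some $y_i=0$, then $\varphi_1=0$, which does not contribute to (16).

Otherwise, put $t_i=\log(\|y_i\|/\|y_{i+1}\|)$. Given $\mathcal A$, the pair $(\hat y_i,t_i)$ is a function of $\hat y_{i+1}$ and $g_{L,i}$. Therefore the $t_i$ are independent given $\mathcal B$, and the law of $t_i$ is its law given $(\mathcal A,\hat y_{i+1},\hat y_i)$. Also $\log\|\varphi_1\|-\sum_{1<i<\nu}t_i$ is $\mathcal B$-measurable.

*Step 3: the density of one increment.* Call $i$ *useful* if its data are good, $z_i$ is admissible, and (13) holds for $\varphi_i$ and $y_i$ at $z_i$. Let $\mathcal E_i$ be the event that $i$ is useful, its minor satisfies Proposition 9, and $\|(g_{L,i},g_{R,i},Z_i)\|\le D$.

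We claim that on $\mathcal E_i$ the variable $t_i$ has a conditional density $q_i$, and that
$$\mathbb E\,[q_i(t_i)1_{\mathcal E_i}]\le K^{234}.\tag{18}$$

Condition on $\mathcal A$ and $\hat y_{i+1}$, with values for which $\mathcal E_i$ is possible. By (17), $w=y_i/\varphi_i(z_i)$ is a fixed translate of $g_{L,i}$. Let $\pi$ be its density. Then $t_i$ is a fixed translate of $\log\|w\|$, and $\hat y_i$ is the direction of $w$ up to a fixed sign.

In the coordinates $w=e^t\theta$, the joint density is $e^{kt}\pi(e^t\theta)$. For $e^t\le K^{11}$ it is at most
$$B(\theta)=\int_{e^s\le K^{11}}\big|\partial_s\big(e^{ks}\pi(e^s\theta)\big)\big|\,ds .$$
The conditional density $q_i$ is the joint density divided by the marginal density of $\theta$. So the conditional expectation in (18) is at most
$$\int B(\theta)\,d\theta\le k+K^{11}\int_{\|w\|\le K^{11}}\|\nabla\pi\| .$$
Since $\mathcal E_i$ is possible, the region $\|w\|\le K^{11}$ lies inside the ball $\|(g_L,g_R,Z)\|\le2D$. Average over $(g_R,Z)$ and apply Proposition 9. This gives (18).

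*Step 4: many increments fluctuate.* The vectors $\varphi_i$ do not depend on the chosen sites. With probability $1-o(1)$, at least half of the indices have good data and satisfy $\Omega_i$. Lemma 8 and the independence of the $z_i$ then show the following. With probability $1-o(1)$, either $\varphi_1=0$ or at least $cK^{-20}\nu$ indices are useful.

Let $S_i=\{t:q_i(t)\le K^{256}\}$, taken to be empty if there is no density. Let $a_i=\mathbb P(t_i\in S_i\mid\mathcal B)$. Each of the following events has probability $O(K^{-22})$:

* $i$ is useful but $\mathcal E_i$ fails, by Proposition 9;
* $\mathcal E_i$ holds but $t_i\notin S_i$, by (18);
* $t_i\in S_i$ but $a_i<K^{-22}$, by the definition of $a_i$.

By Markov's inequality, with probability $1-o(1)$, either $\varphi_1=0$ or at least $cK^{580}$ indices satisfy $t_i\in S_i$ and $a_i\ge K^{-22}$.

Condition on $\mathcal B$ and on all the indicators $1_{t_i\in S_i}$. The $t_i$ remain independent, and those just counted have densities at most $K^{278}$. By Kolmogorov–Rogozin, the probability in (16) is at most
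$$o(1)+CK^{278-290}\log W=o(1).\qquad∎$$

## 7. Proof of the theorem

We finish with a multiscale argument in the style of [FS, vDK].

**Improving the probability.** Let $\Lambda$ be the union of adjacent intervals $\Lambda_1$ and $\Lambda_2$. Two resolvent identities and the bound $\|B_j\|\le C\sqrt W$ give
$$\mathcal T(\Lambda)\le CW(1+\|G_\Lambda\|)\,\mathcal T(\Lambda_1)\mathcal T(\Lambda_2).\tag{19}$$
Put $b_l=W^{200\cdot2^l}$. Let $p_l$ be the supremum over $|E|\le2-\vartheta$ of $\mathbb P(\mathcal T(\Lambda)>1/b_l)$, where $|\Lambda|=4^ln_0$.

Split an interval of length $4^{l+1}n_0$ into quarters. Suppose that three quarters have $\mathcal T\le1/b_l$. Suppose also that the quarters, the halves and the whole interval have resolvent norm at most $b_l^{1/5}$. Then (19) gives
$$\mathcal T\le(CW)^3b_l^{4/5-3}\le1/b_{l+1}.$$
By independence and Lemma 3, as long as $2^l\le\sqrt K$,
$$p_{l+1}\le6p_l^2+56W^9\big(b_l^{-1/10}+e^{-K/3}\big)\le6p_l^2+W^{-2^{l+1}} .$$
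Since $p_0=o(1)$, induction gives $p_l\le e^{-2^l}/10$.

Choose $L=2^l\in[\sqrt K/2,\sqrt K]$ and put $n_1=4^ln_0\le WK^{601}$. Then
$$\mathbb P(\mathcal T(\Lambda)>e^{-L})\le e^{-L}\qquad(|\Lambda|=n_1).\tag{20}$$

**All energies at once.** If $n\le3n_1$ the theorem is trivial, so assume $n>3n_1$. Put $Q=e^{L/10}$, and take a grid of mesh $Q^{-3}$ in $[-2+\vartheta,2-\vartheta]$. Let $\Lambda_j$ be the set of blocks within distance $n_1$ of $j$. Outside probability $n^2W^Ce^{-L/20}$, both of the following hold.

(a) Every interval of $n_1$ blocks has $\mathcal T\le e^{-L}$ at every grid energy.

(b) No two disjoint boxes $\Lambda_j,\Lambda_{j'}$ have eigenvalues in $[-3,3]$ within $2/Q$ of each other.

Statement (a) follows from (20). For (b), condition on one box and apply Lemma 3 to the other. With $c=\delta/4$, the failure probability is at most $e^{-W^c}$.

Let $(\lambda,\psi)$ be a bulk eigenpair with $\|\psi\|=1$, and let $E$ be the nearest grid point. Call $j$ *resonant* if $\|G_{\Lambda_j}(E)\|>Q$. By (b), any two resonant indices are within distance $2n_1$.

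Let $j$ be nonresonant. By (a) and the resolvent identity, the $(j,j\pm n_1)$ blocks of $G_{\Lambda_j}(E)$, when present, have norm at most $C\sqrt WQe^{-L}$. Replacing $E$ by $\lambda$ changes them by at most $2/Q$. The eigenvalue equation on $\Lambda_j$ therefore gives
$$\|\psi_j\|\le e^{-1}\max_\pm\|\psi_{j\pm(n_1+1)}\|.\tag{21}$$
Here $\psi_j$ is the restriction of $\psi$ to block $j$, taken to be zero beyond the ends of the line.

A block $j_0$ maximizing $\|\psi_j\|$ must be resonant. So (21) holds at every $j$ with $\operatorname{dist}(j,j_0)>2n_1$. Iterating it, for any site $x_0$ in block $j_0$,
$$|\psi(x)|\le\min\Big\{1,\ \exp\Big(2-\frac{\operatorname{dist}(x,x_0)}{W(n_1+1)}\Big)\Big\}.$$
Since $2W(n_1+1)\le W^{2+\varepsilon}$, the theorem follows. ∎
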